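\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\Sph{\mathbb{S}^2}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\sn{\mathsf{n}}
\newcommand\sm{\mathsf{m}}
\newcommand\ep{\epsilon}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\spec{\operatorname{spec}}
\newcommand\supp{\operatorname{supp}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exact exponential decay]{Exact exponential decay of many-body eigenfunctions and the asymptotics of the electron density}
\author{Claude}
\date{Autonomous unpublished manuscript}

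\begin{abstract}
We prove that the electron density of any exponentially decaying bound state of an atom or molecule has an exact rate of decay, which is independent of the direction and is given by an ionization threshold. If this threshold is a discrete eigenvalue of the ion, we obtain the leading term and show that it does not vanish. When the successive ionization energies increase, we also show that Agmon's bound for fermions is sharp in all directions of configuration space, provided that it is sharp for the densities of the system and its ions. Positivity of the eigenfunction is never used.
\end{abstract}
\maketitle

\section{Introduction and results}

This paper is about lower bounds for many-body eigenfunctions which match the known upper bounds. The upper bounds are those of Agmon \cite{Ag} below the essential spectrum, and of Froese and Herbst \cite{FH} at all energies; the latter were extended by Vasy \cite{Va} to geometric operators with second order perturbations. Carmona and Simon \cite{CS} proved that Agmon's bound is sharp for positive ground states. This leaves out all excited states and, by the Pauli principle, the ground state of every atom with more than two electrons. For a general eigenfunction the slowest rate of decay is known to be given by a threshold \cite{FH}, and it is attained by the averages over large spheres in configuration space \cite{FHlow}; see also \cite{He}. These results do not say in which directions it is attained.

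The question is of particular interest for the electron density. Its behavior at infinity has been used in quantum chemistry and density functional theory since the formal calculations of Morrell, Parr and Levy \cite{MPL}, Katriel and Davidson \cite{KD} and Almbladh and von Barth \cite{AB}. Upper bounds were proved by M.\ and T.\ Hoffmann-Ostenhof \cite{HH}. Sharp lower bounds and asymptotics have been obtained for positive ground states, such as that of helium \cite{AHHM,CHH,LS}. For $N$ electrons the best result known to us is that of Fournais, M.\ and T.\ Hoffmann-Ostenhof and S{\o}rensen \cite{FHHS}, who determine the rate for the spherically averaged density of a discrete state up to a factor $\sqrt N$. We find the exact rate, in every direction and also for embedded eigenvalues, and then the leading term.

We first describe the general setting. Let $X$ be a Euclidean space and $\{X_a\}$ a finite family of subspaces, closed under intersections and containing $X$ and $\{0\}$. Write $x=x_a+x^a\in X_a\oplus X^a$, $X^a=X_a^\perp$, and let
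\[
H=-\Delta+V,\qquad V=\sum_{X^a\neq\{0\}}V_a(x^a).
\]
Each $V_a$ is real, $\Delta$-compact on $L^2(X^a)$, and $C^1$ outside a compact set, and $|V_a|+|x^a||\nabla V_a|\to0$ at infinity. Wave functions may have finitely many components. Let $H^a=-\Delta_{X^a}+V^a$, where $V^a=\sum_{X^b\subset X^a}V_b$, and let
\[
\Lambda_a=\bigcup_{X^b\subset X^a}\spec_{pp}(H^b);
\]
by convention this set contains $0$. If $H\psi=E\psi$ and $0\neq\psi\in L^2$, put
\[
\kappa=\kappa(\psi)=\sup\{\alpha\geq0:\ e^{\alpha|x|}\psi\in L^2\}.
\]
By \cite{FH}, $\kappa>0$ unless $E$ is a threshold, and $\kappa<\infty$ for a large class of potentials which includes the Coulomb potentials below.

A \emph{gauge} is a convex semialgebraic function $\sn$ on $X$, positively homogeneous of degree one and positive off the origin, such that $\sn(x_a)\le\sn(x)$ for all $a$. The diameter of a configuration of particles, in the center of mass frame, is an example. A unit vector $\omega$ is \emph{critical} for $\sn$ if $\sn(x)\geq\sn(\omega)\,\omega\cdot x$ for all $x$. Our starting point is an anisotropic form of the theorem of Froese and Herbst.

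\begin{thm*}
Suppose that $0<\kappa<\infty$ and that $\sn$ is a gauge. Then the limit
\[
\alpha=-\lim_{R\to\infty}R^{-1}\log\|\psi\|_{L^2(\sn\geq R)}
\]
exists, and $E+\alpha^2\sn(\omega)^2\in\Lambda_a$ for some $a$ and some critical $\omega\in X_a$.
\end{thm*}

The main results concern the Hamiltonian of $N$ electrons,
\[
H_N=\sum_{j=1}^N\big(-\Delta_{x_j}+U(x_j)\big)+\sum_{i<j}\frac{\gamma}{|x_i-x_j|},\qquad U(x)=-\sum_l\frac{Z_l}{|x-R_l|},
\]
on $\cH_N=\bigwedge^NL^2(\R^3;\mathbb C^2)$. There are finitely many nuclei, $Z_l>0$ and $\gamma\geq0$. The $X_a$ are the intersections of the planes $x_j=0$ and $x_i=x_j$. Put $H_0=0$,
\[
E_n=\inf\spec(H_n),\qquad\Lambda^{(n)}=\bigcup_{m\le n}\spec_{pp}(H_m).
\]
The essential spectrum of $H_n$ begins at $E_{n-1}$, see \cite{HS}. The density of $\psi$ is $\rho(x)=N\|\psi(x,\cdot)\|^2$, where the norm includes the sum over all spins.

\begin{thm*}
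Let $\psi$ be an eigenfunction of $H_N$ with $\kappa>0$. Then $E+\kappa^2\in\Lambda^{(N-1)}$, and for every non-empty open set $O\subset\R^3$,
\begin{equation}\label{eq:density}
\lim_{R\to\infty}\frac1R\log\int_{RO}\rho(x)\,dx=-2\kappa\inf_{x\in O}|x|.
\end{equation}
If $E<E_{N-1}$, then also $r^{-1}\log\int_{\Sph}\rho(r\omega)\,d\omega\to-2\kappa$ as $r\to\infty$.
\end{thm*}

So the slowest decay in $\R^{3N}$ is always attained by removing a single electron, in any direction. Let $Q=\sum_lZ_l-\gamma(N-1)$ be the charge that this electron leaves behind.

\begin{thm*}
Suppose in addition that $\tau=E+\kappa^2$ lies below the essential spectrum of $H_{N-1}$. Then the limit
\begin{equation}\label{eq:amplitude}
\cA(\omega)=\lim_{r\to\infty}r^{1-Q/(2\kappa)}e^{\kappa r}\psi(r\omega,\cdot)
\end{equation}
exists in $L^2(\Sph;\mathbb C^2\otimes\cH_{N-1})$, takes values in $\mathbb C^2\otimes\ker(H_{N-1}-\tau)$, and is not zero. In particular, for some $c>0$,
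\[
\int_{\Sph}\rho(r\omega)\,d\omega\sim c\,r^{Q/\kappa-2}e^{-2\kappa r}.
\]
\end{thm*}

We next consider the remaining directions in $\R^{3N}$. For $E<E_{N-1}$ put
\[
\kappa_1^2=E_{N-1}-E,\qquad\kappa_k^2=E_{N-k}-E_{N-k+1},\quad2\le k\le N.
\]
These are the successive ionization energies. If they increase, Agmon's distance from the origin is
\[
d(x)=\sum_{k=1}^N\kappa_k|x|_{(k)},
\]
where $|x|_{(1)}\geq\dots\geq|x|_{(N)}$ are the numbers $|x_j|$ in decreasing order. The following is a fermionic counterpart of the theorem of Carmona and Simon.

\begin{thm*}
Suppose that $0<\kappa_1\le\dots\le\kappa_N$, that $\kappa(\psi)=\kappa_1$, and that $\kappa(\Psi)=\kappa_{k+1}$ for every ground state $\Psi$ of $H_{N-k}$, $1\le k<N$. Then for every non-empty bounded open set $O\subset\R^{3N}$,
\begin{equation}\label{eq:agmon}
\lim_{R\to\infty}R^{-1}\log\|\psi\|_{L^2(RO)}=-\inf_Od.
\end{equation}
\end{thm*}

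\begin{cor*}
Suppose that the lowest $\lceil N/2\rceil$ eigenvalues of $-\Delta+U$ on $L^2(\R^3)$ are simple and that $\gamma>0$ is small. Then every ground state of $H_N$ satisfies \eqref{eq:agmon}, and \eqref{eq:amplitude} with $\tau=E_{N-1}$.
\end{cor*}

\begin{rem*}
We do not prove that $\tau=E_{N-1}$ for the ground state of every molecule. This is the assertion that the amplitude of the lowest channel is non-zero, and an amplitude can vanish, for instance because of a selection rule. The second and third theorems hold whichever channel dominates. In the fourth, the condition $\kappa(\psi)=\kappa_1$ is necessary for \eqref{eq:agmon}, and the other conditions on $\kappa$ are necessary for the same statement about the ions. The monotonicity of the ionization energies is conjectured for atoms, but fails for some molecules \cite{DLN}.
\end{rem*}

The idea of the proofs is to study $-h\log|\psi(x/h)|$ as $h\to0$. In a weak sense this function has limits $u$ along subsequences. If a test function $\varphi$ touches $u$ from below at $y$, then $e^{\varphi(hx)/h}\psi$ concentrates at $y/h$ and is an approximate null vector of the conjugated operator $P$. Hence $i[\re P,\im P]$ cannot be positive there. This is the mechanism of \cite{Va} and of H\"ormander's Carleman estimates \cite{Ho}, localized to a point. Near a collision plane the commutator contains the Mourre commutator of the subsystem, and we obtain a differential inequality for $u$ in the viscosity sense. It yields strong maximum principles, which spread the equality in an upper bound from one point to others. They take the place of the positivity of the heat kernel in \cite{CS}.

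Passing to a logarithmic limit and using viscosity methods is familiar from large deviation theory \cite{EI}. Anisotropic convex weights were used for one-body operators by Herbst and Skibsted \cite{HSk}, who showed that the rate does not depend on the direction in the rotationally invariant case; see also \cite{FHpat}. The proof of \eqref{eq:amplitude} treats the equation as an ordinary differential equation in Hilbert space, in the manner of Agmon and Nirenberg \cite{AN}.

Section~2 contains the local commutator argument. The first two theorems are proved in Section~3, the third in Section~4, and the last one and its corollary in Section~5. The Appendix explains how the Pauli principle enters the Mourre estimate.

\section{Preliminaries}

Let $X_a'$ be the set of points of $X_a$ which lie in no smaller $X_b$. Every point of $X$ belongs to exactly one $X_a'$. The form
\[
S^a=-\Delta_{X^a}-\tfrac12x^a\cdot\nabla V^a
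\]
is bounded on $H^2(X^a)$. Let $\mu_a(\lambda)$ be the infimum of $\liminf\langle f_j,S^af_j\rangle$ over all sequences of unit vectors with $(H^a-\lambda)f_j\to0$. Then $\mu_a$ is lower semicontinuous and equals $+\infty$ off the spectrum. If $\mu<\mu_a(\lambda)$, there is an open interval $J\ni\lambda$ with
\begin{equation}\label{eq:window}
1_J(H^a)S^a1_J(H^a)\geq\mu1_J(H^a).
\end{equation}
We use the Mourre estimate \cite{PSS,FHM} in the following form: $\Lambda_a$ is closed and countable, and
\begin{equation}\label{eq:mourre}
\mu_a\geq0,\qquad\mu_a(\lambda)>0\ \text{ if }\lambda\notin\Lambda_a.
\end{equation}
For $H_n$ acting on $\cH_n$ the same holds with $\Lambda^{(n)}$ in place of $\Lambda_a$; see the Appendix.

Fix an eigenfunction $\psi$ with $0<\kappa<\infty$. Every sequence $h\to0$ has a subsequence along which
\[
\ell(B)=-\lim h\log\|\psi\|_{L^2(B/h)}\in[0,\infty]
\]
exists for all open balls $B$ with rational center and radius. We call
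\[
u(x)=\sup_{B\ni x}\ell(B)
\]
a \emph{rate function} of $\psi$, and limits in $h$ are taken along the corresponding subsequence. The function $u$ is lower semicontinuous, $u(0)=0$ and $u(x)\geq\kappa|x|$. For $t>0$, $t^{-1}u(tx)$ is a rate function too, after a further extraction. If $\varphi$ is continuous, $K$ compact and $O$ open, a covering by small balls gives
\begin{equation}\label{eq:ldp}\begin{split}
\limsup h\log\|e^{\varphi(hx)/h}\psi\|_{L^2(K/h)}&\le\max_K(\varphi-u),\\
\liminf h\log\|e^{\varphi(hx)/h}\psi\|_{L^2(O/h)}&\geq\sup_O(\varphi-u).
\end{split}\end{equation}
All local minima of $u-\varphi$ considered below are understood to be finite.

For a smooth real $F$ let $P=e^F(H-E)e^{-F}$. With $D=-i\nabla$,
\[
\re P=H-E-|\nabla F|^2,\qquad\im P=2\nabla F\cdot D-i\Delta F.
\]
For $v\in H^2$ with compact support, computing $i[\re P,\im P]$ gives
\begin{equation}\label{eq:comm}\begin{split}
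\|Pv\|^2={}&\|\re Pv\|^2+\|\im Pv\|^2+4\int F''(\nabla v,\nabla\bar v)\\
&+\int\big(4F''(\nabla F,\nabla F)-\Delta^2F-2\nabla F\cdot\nabla V\big)|v|^2,
\end{split}\end{equation}
where the last term is interpreted as a quadratic form.

\begin{lemma}\label{lem:local}
Suppose that $\varphi$ is continuous and that $u-\varphi$ has a strict minimum at the center $y$ of a closed ball $B$. Let $F=F_h$ be smooth, with $hF(x/h)\to\varphi(x)$ uniformly on $B$ and $|\nabla F|+|\Delta F|\le C_0$ on $B/h$. Let $\chi\in C_c^\infty(B)$ be radial about $y$ and equal to $1$ near $y$, and let $v$ be $\chi(hx)e^F\psi$, normalized in $L^2$. Then $\|Pv\|$ is exponentially small as $h\to0$, and so is the norm of $v$ outside $O/h$ for each neighborhood $O$ of $y$. For small $h$, $\|v\|_{H^2}$ is bounded in terms of $H$, $E$ and $C_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:ldp}, the norm of $e^F\psi$ on $(B\setminus O)/h$ is exponentially small compared with its norm on $O/h$. Elliptic estimates on balls of radius $1$ give the same for $e^F\nabla\psi$ on the support of $\nabla\chi(hx)$. As $Pe^F\psi=0$, only these terms contribute to $Pv$. The last statement is the elliptic estimate for $P$.
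\end{proof}

The next proposition is the differential inequality on which the paper rests.

\begin{prop}\label{prop:visc}
Let $0\neq y\in X_a'$, and let $\varphi(x)=\varphi_0(x_a)+\frac c2|x^a|^2$, where $\varphi_0$ is smooth near $y$ and $c>0$. Suppose that $u-\varphi$ has a local minimum at $y$, and put $\eta=\nabla\varphi_0(y)$. Then there is $\xi\in X_a$ such that $\xi\cdot\eta=0$ and
\begin{equation}\label{eq:visc}
\varphi_0''(y)(\xi,\xi)+\varphi_0''(y)(\eta,\eta)+c\,\mu_a(E+|\eta|^2-|\xi|^2)\le0.
\end{equation}
\end{prop}

\begin{proof}
Suppose not. The left hand side of \eqref{eq:visc} is lower semicontinuous in $\xi$, and infinite for large $\xi$. So it has a positive lower bound on $X_a\cap\eta^\perp$. This remains true if we subtract a small multiple of $|x-y|^2$ from $\varphi$. We may therefore assume that the minimum is strict, on a ball $B$ which meets only the planes containing $X_a$.

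Apply Lemma~\ref{lem:local} with $F=\varphi(hx)/h$. On $B/h$ we have $V-V^a=o(1)$ and $\nabla(V-V^a)=o(h)$, while $\nabla F\cdot\nabla V^a=ch\,x^a\cdot\nabla V^a$. Since $v$ concentrates at $y/h$ and is bounded in $H^2$, \eqref{eq:comm} becomes
\[
\|\re Pv\|^2+\|\im Pv\|^2+4h\langle v,Gv\rangle=o(h),
\]
where $G=\varphi_0''(y)(D_{x_a},D_{x_a})+\varphi_0''(y)(\eta,\eta)+cS^a$. The expectation of $G$ is bounded, so $\re Pv$ and $\im Pv$ tend to $0$. Thus
\begin{equation}\label{eq:weyl}
(H^a+|D_{x_a}|^2-E-|\eta|^2)v\to0,\quad\eta\cdot D_{x_a}v\to0,\quad\limsup\langle v,Gv\rangle\le0.
\end{equation}

Now take the Fourier transform in $x_a$, with dual variable $\xi$. By \eqref{eq:window} and compactness there are $\delta,\delta'>0$ such that $G\geq\delta'$ on the range of the joint spectral projection
\[
1\big(|\eta\cdot\xi|\le\delta,\ |H^a+|\xi|^2-E-|\eta|^2|\le\delta\big).
\]
By the first two statements in \eqref{eq:weyl}, the component of $v$ orthogonal to this range tends to $0$ in $H^2$. This contradicts the third.
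\end{proof}

\begin{rem}\label{rem:pauli}
For $H_N$, suppose that $n$ of the entries $y_j$ vanish and that the others are distinct. Then $H^a=H_n$, and $v$ is antisymmetric in the $n$ electrons concerned. So $\mu_a$ may be computed on $\cH_n$. It is then infinite below $E_n$ and positive off $\Lambda^{(n)}$.
\end{rem}

\section{The exact rate of decay}

Let $\sn$ be a gauge. A subgradient of $\sn$ at $y$ is a vector $\ell$ with $\ell\cdot x\le\sn(x)$ for all $x$ and $\ell\cdot y=\sn(y)$. If $y\in X_a$ and $\ell$ is a subgradient at $y$, then so is $\ell_a$, because $\sn(x_a)\le\sn(x)$. We fix $\ep>0$, put $\sm=\sn+\ep|x|$, and write $\hat y=y/|y|$.

\begin{lemma}\label{lem:touch}
Let $\sigma>0$ and $\delta\geq0$. Suppose that $u-\sigma\sm-\delta|x|^2$ has a local minimum at $y\in X_a'$, $y\neq0$. Then $\delta=0$, and every subgradient $\ell\in X_a$ of $\sn$ at $y$ is parallel to $y$. In particular $\hat y$ is critical for $\sn$. Moreover $E+\sigma^2\sm(\hat y)^2\in\Lambda_a$.
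\end{lemma}

\begin{proof}
Near $y$ we have $|x|\geq|x_a|+c'|x^a|^2$ for some $c'>0$. So Proposition~\ref{prop:visc} applies with a small $c$ and
\[
\varphi_0=\sigma\ell\cdot x_a+\sigma\ep|x_a|+\delta|x_a|^2.
\]
Here $\eta\cdot y>0$. The three terms in \eqref{eq:visc} are non-negative, so all vanish. If $\delta>0$, then $\varphi_0''$ is positive definite, which is impossible as $\eta\neq0$. If $\delta=0$, the kernel of $\varphi_0''(y)$ is $\R y$. Hence $\eta$ and $\xi$ are parallel to $y$. It follows that $\xi=0$, $\ell=\sn(\hat y)\hat y$ and $\eta=\sigma\sm(\hat y)\hat y$. The last claim follows from \eqref{eq:mourre}.
\end{proof}

\begin{thm}\label{thm:gauge}
The limit $\alpha=-\lim R^{-1}\log\|\psi\|_{L^2(\sn\geq R)}$ exists, and $E+\alpha^2\sn(\omega)^2\in\Lambda_a$ for some $a$ and some critical $\omega\in X_a$. The corresponding limit $\alpha_\sm$ for $\sm$ exists as well. Every rate function satisfies $u\geq\alpha_\sm\sm$, with equality at some point of $\{\sm=1\}$.
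\end{thm}

\begin{proof}
Let $M(R)=-\log\|\psi\|_{L^2(\sm\geq R)}$. This function is finite, continuous and non-decreasing, and $0<\liminf M(R)/R<\infty$.

Suppose that $\sigma>0$, $\theta>1$ and $R_n\to\infty$ satisfy
\begin{equation}\label{eq:scale}
\frac{M(R_n)}{R_n}\to\sigma,\qquad\liminf\frac{M(tR_n)}{R_n}\geq\sigma t\quad\text{for }1<t<\theta.
\end{equation}
Let $u$ be a rate function along a subsequence of $h=1/R_n$. We claim that $u\geq\sigma\sm$ on $\{\sm<\theta\}$, with equality at a point of $\{\sm=1\}$.

The inequality holds on $\{1<\sm<\theta\}$ by \eqref{eq:scale}. Suppose it failed somewhere in $\{\sm\le t\}$, where $1<t<\theta$. For $\sigma'<\sigma$ close to $\sigma$ and small $\delta>0$, the function $u-\sigma'\sm-\delta|x|^2$ would have a negative minimum on this set. The minimum would be attained neither at $0$ nor on the boundary, contrary to Lemma~\ref{lem:touch}. Next, for large $n$ at least half of the mass of $\psi$ in $\{\sm\geq R_n\}$ lies in $\{\sm\le tR_n\}$. By \eqref{eq:ldp} the minimum of $u$ on $\{1\le\sm\le t\}$ is therefore at most $\sigma$. Letting $t\downarrow1$ proves the claim.

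By Lemma~\ref{lem:touch} again, \eqref{eq:scale} implies that
\begin{equation}\label{eq:exceptional}
E+\sigma^2\sm(\omega)^2\in\Lambda_a\ \text{ for some $a$ and some }\omega\in X_a\text{ critical for }\sn.
\end{equation}
Only countably many $\sigma$ have this property. Indeed, two critical vectors satisfy $\sn(\omega')\geq\sn(\omega)\,\omega\cdot\omega'$, and the same with the roles exchanged. So $|\sn(\omega)-\sn(\omega')|\le C|\omega-\omega'|^2$, and $\sn$ is constant on rectifiable arcs of critical vectors. The critical set is semialgebraic, so $\sn$ takes finitely many values on it.

If $M(R)/R$ had no limit, we could choose
\[
\liminf M(R)/R<\sigma<\sigma_1<\limsup M(R)/R
\]
with $\sigma$ not satisfying \eqref{eq:exceptional}. Take $R_n'\to\infty$ with $M(R_n')\geq\sigma_1R_n'$, and let $R_n$ be the largest $R<R_n'$ with $M(R)=\sigma R$. Then $R_n\to\infty$. Since $M$ is monotone, $M(R)\geq\sigma R$ for $R_n\le R\le(\sigma_1/\sigma)R_n'$. Thus \eqref{eq:scale} holds with $\theta=\sigma_1/\sigma$, a contradiction.

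So $\alpha_\sm$ exists, and \eqref{eq:scale} holds with $\sigma=\alpha_\sm$ for every $\theta$ and every sequence $R_n\to\infty$. This proves the statements about $\sm$, as well as \eqref{eq:exceptional} for $\sigma=\alpha_\sm$. Finally $\sn\le\sm\le(1+C\ep)\sn$, and both the critical set and $\Lambda_a$ are closed. The statements about $\sn$ follow as $\ep\to0$.
\end{proof}

From now on $H=H_N$. The following lemma excludes the possibility that several electrons escape together. It is here that we use that they repel each other.

\begin{lemma}\label{lem:kink}
Let $y\in X_a'$ with $u(y)<\infty$ and $y_1\neq0$, and suppose that $I=\{j:y_j=y_1\}$ has at least two elements. Let $\bar x$ be the mean of the $x_j$, $j\in I$, fix $\omega\in\Sph$, and put $z=(\omega\cdot(x_j-\bar x))_{j\in I}$. Then there are no $\ell\in X_a$ and $\theta>0$ such that
\[
u(x)\geq u(y)+\ell\cdot(x-y)+\theta|z|\quad\text{near }y.
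\]
\end{lemma}

\begin{proof}
Suppose there are. We regard $z$ as the orthogonal projection of $x$ to a subspace of $X^a$. For a large constant $K$ put $L=(Kh)^{-1/2}$ and
\[
F=\ell\cdot x-\frac h2|x-y/h|^2+G(z),\qquad G(z)=\frac\theta2(L^2+|z|^2)^{1/2}+\frac{Kh}2|z|^2.
\]
Lemma~\ref{lem:local} applies on a sufficiently small ball of radius less than $\theta/K$, with $C_0$ independent of $K$. Below, $c$ and $C$ are positive constants independent of $K$, and $h$ is small depending on $K$.

We have $\Delta^2F=O(L^{-3})=o(h)$ and $F''=G''-h$. The vector $\nabla G$ is a positive multiple of $z$, and the $z$-component of $\nabla F$ is $\beta\nabla G$ with $\frac12\le\beta\le1$. For $i,j\in I$,
\[
z\cdot\nabla|x_i-x_j|^{-1}=-(z_i-z_j)^2|x_i-x_j|^{-3}\le0.
\]
The other terms of $V$ contribute $O(h^2)$ to $\nabla G\cdot\nabla V$. The remaining part of $\nabla F\cdot\nabla V$ is $-h\,x^a\cdot\nabla V^a+O(h^2)$. So \eqref{eq:comm} gives
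\begin{equation}\label{eq:kink}
\int G''(\nabla_zv,\nabla_z\bar v)+G''(\nabla G,\nabla G)|v|^2\le Ch.
\end{equation}

Where $|z|\geq L$ we have $G''\geq Kh$ and $|\nabla G|\geq c$, so the integrand is at least $cKh|v|^2$. Where $|z|\le L$ it is at least $cL^{-1}(|\nabla_zv|^2+L^{-2}|z|^2|v|^2)$. The Poincar\'e inequality on $\{|z|\le2L^{1/2}\}$ gives
\[
\int_{|z|\le L}|v|^2\le CL\int_{|z|\le L}|\nabla_zv|^2+L^{-2}|z|^2|v|^2.
\]
As $L^{-2}=Kh$, the left hand side of \eqref{eq:kink} is at least $cKh$. This is impossible for large $K$.
\end{proof}

\begin{thm}\label{thm:density}
Every rate function satisfies $u(x_1,0,\dots,0)=\kappa|x_1|$ for all $x_1\in\R^3$. Moreover $E+\kappa^2\in\Lambda^{(N-1)}$, and \eqref{eq:density} holds. If $E<E_{N-1}$, then $r^{-1}\log\int_{\Sph}\rho(r\omega)\,d\omega\to-2\kappa$.
\end{thm}

\begin{proof}
For $e\in\Sph$ and $\delta>0$ put
\[
f(x_1)=|x_1|+\tfrac12e\cdot x_1,\qquad\sn=\delta\max_jf(x_j),\qquad\sm=\sn+|x|.
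\]
The projections $x\mapsto x_a$ replace some entries by $0$ and others by averages, so $\sn$ is a gauge. Write $\alpha_\delta=\alpha_\sm$. Then $\kappa/(1+\frac32\delta)\le\alpha_\delta\le\kappa$.

Let $u$ be a rate function. By Theorem~\ref{thm:gauge}, $u-\alpha_\delta\sm$ attains its minimum $0$ at some $y\in X_a'$ with $\sm(y)=1$. By symmetry we may assume that $f(y_1)=\max_jf(y_j)$. Put $I=\{j:y_j=y_1\}$ and $\zeta=\nabla f(y_1)\neq0$. With the notation of Lemma~\ref{lem:kink} for $\omega=\hat\zeta$,
\[
\sm(x)\geq\hat y\cdot x+\delta\max_{j\in I}\zeta\cdot x_j\geq\hat y\cdot x+\delta\,\zeta\cdot\bar x+c|z|,
\]
with equality at $y$. So that lemma shows that $I=\{1\}$. Then $\delta(\zeta,0,\dots,0)$ is a subgradient of $\sn$ at $y$ which lies in $X_a$. By Lemma~\ref{lem:touch} it is parallel to $y$. Hence
\[
\hat y=(\pm e,0,\dots,0).
\]
By Remark~\ref{rem:pauli}, $E+\alpha_\delta^2\sm(\hat y)^2\in\Lambda^{(N-1)}$. Letting $\delta\to0$ we find $E+\kappa^2\in\Lambda^{(N-1)}$. Also $|y|\to1$ and $u(y)=\alpha_\delta\le\kappa$. By lower semicontinuity, and since $u\geq\kappa|x|$, there is $\omega_0\in\Sph$ with $u(\omega_0,0,\dots,0)=\kappa$.

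Keep $\omega_0$ fixed and repeat the argument with any $e\neq-\omega_0$. Now
\[
\alpha_\delta\le\frac\kappa{\sm(\omega_0,0,\dots,0)}<\frac\kappa{1+\delta/2}.
\]
If $\hat y=(-e,0,\dots,0)$, this would give $u(y)<\kappa|y|$. So the sign is $+$, and in the limit $u(e,0,\dots,0)=\kappa$. The case $e=-\omega_0$ follows by lower semicontinuity, and all radii are obtained by scaling.

Every sequence $R\to\infty$ has a subsequence which defines a rate function. So \eqref{eq:ldp} gives the lower bound in \eqref{eq:density}. The upper bound is immediate from the definition of $\kappa$.

For the last statement let $p(r)=r^2\int_{\Sph}\rho(r\omega)\,d\omega$. Pair the equation with $\psi$ on $\{|x_1|=r\}$, and drop the non-negative terms. This gives the inequality $p''\geq(E_{N-1}-E)p$ for large $r$, in the sense of distributions; cf.\ \cite{HH}. As $p$ is integrable, $p(r')\le e^{-c(r'-r)}p(r)$ for $r'\geq r$ and $r$ large. Thus $c\int_r^\infty p\le p(r)\le\int_{r-1}^\infty p$, and the statement follows from \eqref{eq:density}.
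\end{proof}

\section{Asymptotics of the density}

We now look more closely at the region where one electron is far away. Levels of the ion below $\tau$ correspond to channels with slower decay, whose amplitudes vanish. They are controlled by a Carleman estimate. The same estimate shows that the amplitude of the level $\tau$ cannot vanish.

\begin{thm}\label{thm:asymp}
Suppose that $\kappa>0$ and that $\tau=E+\kappa^2$ lies below the essential spectrum of $H_{N-1}$. Then the limit \eqref{eq:amplitude} exists, takes values in $\mathbb C^2\otimes\ker(H_{N-1}-\tau)$, and is not zero.
\end{thm}

\begin{proof}
Write $x=(r\omega,x')$, $T=H_{N-1}-\tau$ and $k(r)=\kappa-Q/(2\kappa r)$. Let $\Pi$ be the spectral projection of $T$ for $(-\infty,0]$. It has finite rank on $\cH_{N-1}$, and $\langle x'\rangle\Pi$ is bounded because discrete eigenfunctions decay exponentially. Subscripts $-,0,+$ denote the components on which $T<0$, $T=0$, $T>0$. On the first and the last of these, $|T|\geq c>0$.

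Let $\zeta$ be a smooth function of $|x'|/r$, equal to $1$ for $|x'|\le r/4$ and to $0$ for $|x'|\geq r/2$. Let $\chi(r)$ be smooth, $0$ for $r\le R$ and $1$ for $r\geq R+1$, with $R$ large. We consider
\[
v(r)=\chi(r)\,r^{1-Q/(2\kappa)}e^{\kappa r}(\zeta\psi)(r\omega,x')
\]
as a function with values in $L^2(\Sph;\mathbb C^2\otimes\cH_{N-1})$. For every $\ep>0$ we have $e^{(\kappa-\ep)|x|}\psi\in H^2$. So $e^{-\ep r}v$ and its first two derivatives are in $L^2(dr)$. Where $\zeta\neq1$ we have $|x|\geq(17/16)^{1/2}r$. Hence, for some $\beta_0>0$, the function $e^{(\kappa+2\beta_0)r}(1-\zeta)\psi$ is in $H^2$ for large $r$. In particular it suffices to study $v$. The equation for $\psi$ becomes
\begin{equation}\label{eq:ode}
\cP v:=-v''+2kv'+(T-r^{-2}\Delta_{\Sph})v=Wv+f,\qquad e^{\beta_0r}f\in L^2.
\end{equation}
Here $f$ comes from the cutoffs. The real multiplication operator $W$ is supported in $|x'|\le r/2$ and is $O(\langle x'\rangle r^{-2})$. Therefore
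\begin{equation}\label{eq:W}
\|W\|\le Cr^{-1},\qquad\|\Pi W\|\le Cr^{-2}.
\end{equation}

Let $\phi(r)$ be a weight for which $|\phi'|+r|\phi''|+r^2|\phi'''|$ is sufficiently small on $r\geq R$. Put $w=e^\phi v$, $g=e^\phi\cP v$ and $m=2k\phi'+\phi'^2-\phi''$. Then
\[
g=-w''+2(k+\phi')w'+(T-r^{-2}\Delta_{\Sph}-m)w.
\]
In what follows all norms are in $L^2(dr)$, and constants without a prime are independent of $R$. If $w$ decays exponentially, then
\begin{equation}\label{eq:real}
\re\langle g,w\rangle\geq\|w'\|^2+\langle w,(T-2k\phi'-\phi'^2-k')w\rangle,
\end{equation}
and likewise for each of the three components. For a single mode, on which $T$ is a constant $\le0$ and $-\Delta_{\Sph}=l(l+1)$, put
\[
\mathcal F=r^2|w'|^2-\big(r^2T+l(l+1)-r^2m\big)|w|^2.
\]
Then $\mathcal F(R)=0$, and
\begin{equation}\label{eq:energy}\begin{split}
\mathcal F'&=\big(2r+4r^2(k+\phi')\big)|w'|^2+\big((r^2m)'-2rT\big)|w|^2-2r^2\re(g\bar w')\\
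&\geq\kappa r^2|w'|^2+\big((r^2m)'-2rT\big)|w|^2-Cr^2|g|^2.
\end{split}\end{equation}
We use \eqref{eq:real} for $w_+$, and \eqref{eq:energy}, integrated and summed over the modes, for $w_-$. The result is
\begin{equation}\label{eq:pm}
\|w_+\|+\|w_+'\|\le C\|g_+\|,\qquad\|r^{1/2}w_-\|+\|rw_-'\|\le C\|rg_-\|.
\end{equation}
These estimates hold whenever $\phi$ is bounded above: apply them to $\phi-\ep r$ and let $\ep\to0$. By \eqref{eq:ode} and \eqref{eq:W},
\begin{equation}\label{eq:source}
\|r\Pi g\|+\|g_+\|\le C\|r^{-1}w\|+C\|re^\phi f\|.
\end{equation}

\emph{A polynomial bound.} Take $\phi=-\ep r-\frac14\log r$. Then $-2k\phi'-\phi'^2-k'\geq c/r$, so \eqref{eq:real} gives $\|r^{-1/2}w_0\|\le C\|r^{1/2}g_0\|$. Together with \eqref{eq:pm} and \eqref{eq:source},
\[
\|r^{-1/2}w\|\le C\|r^{-1}w\|+C',
\]
uniformly in small $\ep$. For large $R$ the first term on the right can be absorbed. Hence $r^{-3/4}v\in L^2$.

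\emph{Convergence.} Take $\phi=0$. The right hand side of \eqref{eq:source} is now known to be finite. By \eqref{eq:pm}, $v_\pm\in H^1(dr)$, so $v_\pm(r)\to0$. For a mode of $v_0$ put $n(r)=\int_R^rs^2|v'(s)|^2\,ds$. Then $n'\geq\mathcal F$, and \eqref{eq:energy} gives
\[
n'\geq\kappa n-C\|rg\|^2.
\]
Since $n$ does not grow exponentially, $\kappa n\le C\|rg\|^2$. Summing over the modes, $rv_0'\in L^2$. Thus $v_0'$ is integrable, and $v(r)$ tends to a limit $\cA$ with $T\cA=0$.

\emph{Non-vanishing.} Suppose that $\cA=0$. Then $v_0\in L^2$ by Hardy's inequality, so $v\in L^2$. For small $\beta\in(0,\beta_0)$ and $\delta>0$, take the bounded weight with $\phi(R)=0$ and
\[
\phi'=b-r^{-5/2},\qquad b=\beta(1+\delta r)^{-7/4}.
\]
Then $(r^2\phi')'\geq\frac14rb+\frac12r^{-3/2}$. The terms of $(r^2m)'$ other than $2k(r^2\phi')'$ are bounded by $C(\beta+r^{-1})(rb+r^{-3/2})$. So $(r^2m)'\geq cr^{-3/2}$, uniformly in $\delta$, if $\beta$ is small and $R$ is large.

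For a mode of $w_0$ we have $w,rw'\in L^2$ and $r^2m\le C'r^{1/4}$, with $C'$ depending on $\delta$. Therefore $\liminf_{r\to\infty}\mathcal F\le0$, and \eqref{eq:energy} gives $\|r^{-3/4}w_0\|\le C\|rg_0\|$. With \eqref{eq:pm} and \eqref{eq:source} we obtain
\[
\|r^{-3/4}w\|\le C\|r^{-1}w\|+C\|re^{\beta r}f\|.
\]
Absorb the first term on the right and let $\delta\to0$. We find that $r^{-3/4}e^{\beta r}v\in L^2$. It follows that $e^{(\kappa+\beta/2)|x_1|}\psi\in L^2$, which contradicts \eqref{eq:density}.
\end{proof}

\section{Lower bounds in all directions}

In this section $E<E_{N-1}$ and $0<\kappa_1\le\dots\le\kappa_N$. In particular the ground state energies of the ions are discrete eigenvalues. Note that $\kappa_1^2+\dots+\kappa_k^2=E_{N-k}-E$. We begin with the local form of Agmon's estimate.

\begin{lemma}\label{lem:agmon}
Suppose that $u-\varphi$ has a local minimum at a point $y$ with exactly $k\geq1$ non-zero entries. Suppose that near $y$ the function $\varphi$ has Lipschitz constant $L$, and is symmetric in the remaining $N-k$ variables. Then $L^2\geq\kappa_1^2+\dots+\kappa_k^2$. Consequently every rate function satisfies $u\geq d$.
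\end{lemma}

\begin{proof}
Subtract $|x-y|^2$ from $\varphi$, and apply Lemma~\ref{lem:local} on a small ball, with $F$ a radial mollification of $\varphi(hx)/h$. Then
\[
\langle v,(H-E-|\nabla F|^2)v\rangle\to0.
\]
Dropping the kinetic energy and the repulsion of the $k$ distant electrons, we have $\langle v,Hv\rangle\geq E_{N-k}-o(1)$. Shrinking the ball gives the first statement.

If $u<d$ somewhere, then for suitable $\theta<1$ and $C$ the function $u-\min(\theta d,C)$ has a negative minimum at some $y\neq0$. Let $y$ have $k$ non-zero entries, and let $\tilde d$ be $d$ with the other variables set equal to $0$. Then $\tilde d\le d$, with equality at $y$, and $\tilde d$ has Lipschitz constant $(\kappa_1^2+\dots+\kappa_k^2)^{1/2}$. So $\varphi=\min(\theta\tilde d,C)$ contradicts the first statement.
\end{proof}

The next lemma relates the slope of $u$ transversal to a collision plane to the decay of the ground states of the ion.

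\begin{lemma}\label{lem:emit}
Let $1\le k<N$ and $y=(y_1,\dots,y_k,0,\dots,0)\in X_a'$, with distinct non-zero $y_j$. Let $\varphi_1$ be smooth near $y$ in $X_a$, with $|\nabla\varphi_1(y)|^2=E_{N-k}-E$. Suppose that for some $\omega\in\Sph$, $\sigma>\kappa_{k+1}$ and $\theta>0$,
\[
u(x)-\varphi_1(x_a)-\sigma(\omega\cdot x_{k+1})_+-\theta|x^a|
\]
has a local minimum at $y$. Then $H_{N-k}$ has a ground state $\Psi$ with $\kappa(\Psi)>\kappa_{k+1}$.
\end{lemma}

\begin{proof}
We subtract $|x_a-y|^2$ from $\varphi_1$. If $k+2\le N$, we also decrease $\sigma$ so that $\sigma^2<\kappa_{k+1}^2+\kappa_{k+2}^2$. Write $s=\omega\cdot x_{k+1}$ and $x''=(x_{k+2},\dots,x_N)$.

Fix $\sigma_1\in(\kappa_{k+1},\sigma)$ and a large $R$. Let $g$ be smooth and non-decreasing, with $g(s)=0$ for $s\le R$ and $g(s)=\sigma_1(1-s^{-1/2})$ for $s\geq2R$. For a large $K$ put
\[
F=\varphi_1(hx_a)/h+G(s),\qquad G(s)=\int_0^sg(t)(1+Kht)\,dt.
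\]
We work on a ball $B$ about $y$ so small that $G'\le\sigma$ on $B/h$. Lemma~\ref{lem:local} then applies to the normalizations of both
\[
w=\chi(hx)e^{\varphi_1(hx_a)/h}\psi\quad\text{and}\quad v=e^Gw.
\]
The constants $c$ and $C$ below are independent of $K$ and $h$.

We have $G''\geq0$, and $G''G'^2\geq c(s^{-3/2}+Kh)$ for $s\geq2R$. The terms $G''''$ and $G'\,\omega\cdot\nabla U(x_{k+1})$ are supported in $s\geq R$ and are $O(s^{-2})$. So \eqref{eq:comm} gives
\begin{equation}\label{eq:emit}
c\int_{s\geq2R}(s^{-3/2}+Kh)|v|^2\le Ch\|v\|^2+C\int_{s\geq R}\Big(s^{-2}+\sum_{j>k+1}|x_{k+1}-x_j|^{-2}\Big)|v|^2.
\end{equation}

The sum is $O(s^{-2})$ where $|x''|\le s/2$. For the rest, choose a function $\zeta$ of $s$ and $|x''|$ which equals $1$ on $\{s\geq R,\ |x''|\geq s/2\}$, is supported in $\{s\geq R/2,\ |x''|\geq s/4\}$, and satisfies $|\nabla\zeta|\le C/s$. Consider $H_{N-k-1}$ on antisymmetric functions supported in $|x''|\geq R/8$. By Persson's characterization of the essential spectrum (see \cite{HS}), it is at least $E_{N-k-2}-o(1)$ as $R\to\infty$. By the choice of $\sigma$, if $R$ is large and $B$ and $h$ are small, it follows that
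\[
\langle\zeta v,\re P\,\zeta v\rangle\geq c\|\zeta v\|_{H^1}^2.
\]
Since $P\zeta v=\zeta Pv+[P,\zeta]v$, an integration by parts gives
\[
\|\zeta v\|_{H^1}^2\le C\|Pv\|^2+C\int_{s\geq R/2}s^{-2}|v|^2.
\]
By Hardy's inequality this controls the rest of the sum in \eqref{eq:emit}. The right hand side of \eqref{eq:emit} is therefore at most $Ch\|v\|^2+C\int_{s\geq R/2}s^{-2}|v|^2$. Fix $K$ large. Then this quantity can be absorbed into the left hand side, except on a set $\{s\le R_1\}$, where $|v|\le C|w|$. We conclude that
\begin{equation}\label{eq:uniform}
\int_{s\geq0}e^{2\sigma_2s}|w|^2\le C'\|w\|^2
\end{equation}
uniformly in $h$, for any fixed $\sigma_2\in(\kappa_{k+1},\sigma_1)$.

Now normalize $w$. It is antisymmetric in the last $N-k$ electrons, and Lemma~\ref{lem:local} gives
\[
\langle w,(|D_{x_a}|^2+H_{N-k}-E_{N-k})w\rangle\to0.
\]
So the component of $w$ orthogonal to the ground states of $H_{N-k}$ tends to $0$. These ground states form a finite dimensional space. Along a subsequence, the partial trace of $|w\rangle\langle w|$ over the first $k$ electrons therefore converges in trace norm to a density matrix on this space. By \eqref{eq:uniform} and Fatou's lemma, any non-zero $\Psi$ in its range satisfies $\int_{s\geq0}e^{2\sigma_2s}|\Psi|^2<\infty$. By \eqref{eq:density}, applied to $\Psi$, this implies $\kappa(\Psi)\geq\sigma_2$.
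\end{proof}

\begin{thm}\label{thm:agmon}
Suppose that $\kappa(\psi)=\kappa_1$, and that $\kappa(\Psi)=\kappa_{k+1}$ for every ground state $\Psi$ of $H_{N-k}$, $1\le k<N$. Then $d$ is the only rate function of $\psi$, and \eqref{eq:agmon} holds.
\end{thm}

\begin{proof}
Let $u$ be a rate function. We know that $u\geq d$. We show by induction on $k$ that $u=d$ at the points with at most $k$ non-zero entries. For $k=1$ this is Theorem~\ref{thm:density}. Assume it for some $k<N$. By symmetry and lower semicontinuity it suffices to obtain a contradiction from $u(x^0)>d(x^0)$, where
\[
x^0=(r_1\omega_1,\dots,r_{k+1}\omega_{k+1},0,\dots,0),\qquad r_1>\dots>r_{k+1}>0,\quad\omega_j\in\Sph.
\]

Follow the Agmon geodesic backwards from $x^0$ until electron $k+1$ reaches the origin. That is, put $t_0=r_{k+1}/\kappa_{k+1}$ and
\[
y=(y_1,\dots,y_k,0,\dots,0),\qquad y_j=(r_j-t_0\kappa_j)\omega_j.
\]
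As the $\kappa_j$ increase, $|y_1|>\dots>|y_k|>0$. Write $\omega=\omega_{k+1}$, $x''=(x_{k+2},\dots,x_N)$, and
\begin{gather*}
\varphi_*=\sum_{j\le k+1}\kappa_j|x_j|,\qquad t=\frac{|x_{k+1}|}{\kappa_{k+1}},\\
q=\sum_{j\le k}\big(|x_j|-|y_j|-\kappa_jt\big)^2+|\hat x_j-\omega_j|^2.
\end{gather*}
The flow lines of $\nabla\varphi_*$ are straight. Along them $q$ and the $\hat x_j$ are constant, and $t$ increases at unit speed. Consider the compact set
\[
\Omega=\{t\le t_0,\ q\le\delta^2,\ |x''|\le\delta\}.
\]
If $\delta$ is small, then on $\Omega$ the radii $|x_1|>\dots>|x_k|$ exceed all the others, so
\begin{equation}\label{eq:below}
u\geq d\geq\varphi_*+\kappa_{k+1}|x''|.
\end{equation}
By lower semicontinuity we may also assume that $u\geq\varphi_*+c$, with $c>0$, on the part $\Omega_0$ of $\Omega$ where $t=t_0$ and $\hat x_{k+1}\cdot\omega\geq1-2\delta$.

We use the barrier $\varphi=\varphi_*+\ep(b+|x''|)$, where
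\[
b=t(\hat x_{k+1}\cdot\omega-1+\delta)+\delta t^2/t_0-Kq,\qquad K=2t_0/\delta.
\]
Then $b\le0$ where $t=0$, where $q=\delta^2$, and where $t=t_0$ outside $\Omega_0$. By \eqref{eq:below}, for small $\ep$ we have $u\geq\varphi$ on $\partial\Omega$ and on $\Omega\cap\{t=0\}$. We claim that $u\geq\varphi$ on all of $\Omega$ if $\ep$ is small.

Otherwise $u-\varphi$ has a negative minimum at an interior point $p$ with $t>0$. Near $p$, the square of the Lipschitz constant of $\varphi$ is at most $\kappa_1^2+\dots+\kappa_{k+1}^2+C\ep$. So $x''=0$ at $p$, by Lemma~\ref{lem:agmon}. We can now apply Proposition~\ref{prop:visc} and Remark~\ref{rem:pauli} at $p$, with $\varphi_0=\varphi_*+\ep b$. We obtain $\xi$ with
\begin{equation}\label{eq:barrier}
\varphi_0''(\xi,\xi)+\varphi_0''(\eta,\eta)\le0,\qquad|\xi|^2\le E+|\eta|^2-E_{N-k-1}\le C\ep.
\end{equation}
On the other hand $b''=b_1+b_2t''$, where the matrix $b_1$ and the scalar $b_2$ are bounded on $\Omega$, and $\varphi_*''\geq\kappa_{k+1}^2t''\geq0$. Hence $\varphi_0''\geq\ep b_1$ for small $\ep$. The vector $\eta_*=\nabla\varphi_*(p)$ lies in the kernel of $t''$. Differentiating $b$ twice along the flow line therefore gives $b_1(\eta_*,\eta_*)=2\delta/t_0$. Since $\eta=\eta_*+O(\ep)$,
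\[
\varphi_0''(\xi,\xi)+\varphi_0''(\eta,\eta)\geq\ep\,(2\delta/t_0-C\ep)>0.
\]
This contradicts \eqref{eq:barrier}, and proves the claim.

By the inductive hypothesis $u(y)=d(y)=\varphi(y)$. Near $y$ we have $q\le C(|x_a-y|^2+|x_{k+1}|^2)$, where $x_a=(x_1,\dots,x_k)$. The part of $\varphi$ which is homogeneous of degree one in $x_{k+1}$ is
\[
\Big(\kappa_{k+1}-\frac{\ep(1-\delta)}{\kappa_{k+1}}\Big)|x_{k+1}|+\frac\ep{\kappa_{k+1}}\,\omega\cdot x_{k+1}.
\]
It is at least $\sigma(\omega\cdot x_{k+1})_++2\theta|x_{k+1}|$ for some $\sigma>\kappa_{k+1}$ and some $\theta\in(0,\ep)$. Thus the hypotheses of Lemma~\ref{lem:emit} hold with
\[
\varphi_1=\sum_{j\le k}\kappa_j|x_j|-C|x_a-y|^2.
\]
Its conclusion contradicts our assumption on the ground states of $H_{N-k}$. This completes the induction. As $d$ is continuous, \eqref{eq:agmon} now follows from \eqref{eq:ldp}.
\end{proof}

\begin{cor}
Suppose that the lowest $\lceil N/2\rceil$ eigenvalues $e_1<e_2<\cdots$ of $-\Delta+U$ are simple, and that $\gamma>0$ is small. Then every ground state of $H_N$ satisfies \eqref{eq:agmon}, and \eqref{eq:amplitude} with $\tau=E_{N-1}$.
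\end{cor}

\begin{proof}
Let $n\le N$ and $m=\lceil n/2\rceil$. For $\gamma=0$ the ground states of $H_n$ form a single spin singlet or doublet. So for small $\gamma$, $E_n$ is separated from the rest of $\Lambda^{(n)}$ by a gap which is uniform in $\gamma$; the same is true of $E_{n-1}$. We have $E_{n-1}-E_n=-e_m+O(\gamma)$. If $\phi_m$ is the normalized orbital of energy $e_m$ and $2m\le N$, first order perturbation theory gives
\[
E_{2m}-2E_{2m-1}+E_{2m-2}=\gamma\iint\frac{|\phi_m(x)|^2|\phi_m(x')|^2}{|x-x'|}\,dx\,dx'+O(\gamma^2)>0.
\]
Hence the ionization energies are positive and increasing.

It remains to show that $\kappa(\Psi)^2=E_{n-1}-E_n$ for the ground states $\Psi$ of $H_n$. Suppose that this fails for normalized $\Psi_j$ with $\gamma_j\to0$. By Theorem~\ref{thm:density} and the uniform gap, there is $\sigma>\sqrt{-e_m}$ with $\kappa(\Psi_j)>\sigma$ for all large $j$. We can choose $\sigma$ so that, at $\gamma=0$, $\lambda=E_n+\sigma^2\notin\Lambda^{(n)}$.

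The norms $\|e^{\sigma\langle x\rangle}\Psi_j\|$ are then bounded, as in \cite{Pe}. Indeed, otherwise the normalized vectors $v_j$ would tend to $0$ locally along a subsequence, while remaining bounded in $H^2$. The identities of \cite[Lemma~2.2]{FH} would give $(H_n-\lambda)v_j\to0$ and $\limsup\langle v_j,Sv_j\rangle\le0$, where $S$ is the form $S^a$ belonging to $H_n$. As $\gamma_j\to0$, the same relations would hold for the operators at $\gamma=0$, contrary to \eqref{eq:mourre}.

A subsequence of the $\Psi_j$ thus converges to a ground state $\Psi$ at $\gamma=0$ with $\kappa(\Psi)\geq\sigma$. But $\Psi$ is a Slater determinant whose density is at least $|\phi_m|^2$, and $\kappa(\phi_m)=\sqrt{-e_m}$ by Theorem~\ref{thm:density} with $N=1$. This is a contradiction.
\end{proof}

\appendix

\section{The Mourre estimate and the Pauli principle}

We deduce \eqref{eq:mourre} for $H_n$ on $\cH_n$, with the set $\Lambda^{(n)}$, from the statement without symmetry. The argument is the usual localization of \cite{FHM}. Non-negativity is inherited by restriction. Let $f_j\in\cH_n$ be unit vectors with $(H_n-\lambda)f_j\to0$ and $\langle f_j,Sf_j\rangle\to0$. We must show that $\lambda\in\Lambda^{(n)}$.

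Let $m\geq0$ be the largest integer such that, for some $R$, the mass of $f_j$ in $\{|x_1|,\dots,|x_m|\le R\}$ does not tend to $0$. Pass to a subsequence on which this mass is bounded below. Take a partition $\chi_j^2+\tilde\chi_j^2=1$, depending symmetrically on $x_1,\dots,x_m$, where $\chi_j$ localizes these variables at a scale $R_j$. If $R_j\to\infty$ slowly enough along a further subsequence, the distribution of $x_1,\dots,x_m$ in $g_j=\chi_jf_j$ is tight. By the choice of $m$, the other electrons tend to infinity in probability.

Both $g_j$ and $\tilde\chi_jf_j$ are approximate eigenvectors, and the localization error for $S$ tends to $0$. Non-negativity, applied to $\tilde\chi_jf_j$, gives $\limsup\langle g_j,Sg_j\rangle\le0$. On $g_j$ we may replace $H_n$ by $H_m+H'$ and $S$ by $S_m+S'$, up to errors which tend to $0$. Here $H'$ consists of the kinetic energy and the mutual repulsion of the last $n-m$ electrons. The repulsion is homogeneous of degree $-1$, so $S'\geq\frac12H'\geq0$.

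Since $H'$ commutes with $H_m$ and $S_m$, \eqref{eq:window} and non-negativity give $\liminf\langle g_j,S_mg_j\rangle\geq0$. Hence $\langle g_j,H'g_j\rangle\to0$, and so $(H_m-\lambda)g_j\to0$. If $\lambda$ were not an eigenvalue of $H_m$ on $\cH_m$, then by local compactness
\[
1(|x_1|,\dots,|x_m|\le R)\,1(|H_m-\lambda|<\delta)\to0
\]
in norm as $\delta\to0$. This would force the mass considered above to tend to $0$. So $\lambda\in\spec_{pp}(H_m)\subset\Lambda^{(n)}$.

The same localization, together with the virial theorem, shows that $\Lambda^{(n)}$ is closed. Indeed, at each point of $\Lambda^{(n)}$ one obtains a sequence as above from an eigenfunction of some $H_m$ and $n-m$ widely separated electrons of small kinetic energy. Thus $\Lambda^{(n)}$ is the zero set of a non-negative lower semicontinuous function.

\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

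\bibitem{AN} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967).

\bibitem{AHHM} R.~Ahlrichs, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and J.~D. Morgan III, \emph{Bounds on the decay of electron densities with screening}, Phys. Rev. A \textbf{23} (1981).

\bibitem{AB} C.-O. Almbladh and U.~von Barth, \emph{Exact results for the charge and spin densities, exchange-correlation potentials, and density-functional eigenvalues}, Phys. Rev. B \textbf{31} (1985).

\bibitem{CS} R.~Carmona and B.~Simon, \emph{Pointwise bounds on eigenfunctions and wave packets in $N$-body quantum systems. V}, Comm. Math. Phys. \textbf{80} (1981).

\bibitem{CHH} J.-M. Combes, M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, \emph{Asymptotics of atomic ground states: the relation between the ground state of helium and the ground state of He$^+$}, J. Math. Phys. \textbf{22} (1981).

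\bibitem{DLN} S.~Di Marino, M.~Lewin and L.~Nenna, \emph{Ground state energy is not always convex in the number of electrons}, J. Phys. Chem. A \textbf{128} (2024).

\bibitem{EI} L.~C. Evans and H.~Ishii, \emph{A PDE approach to some asymptotic problems concerning random differential equations with small noise intensities}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2} (1985).

\bibitem{FHHS} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and T.~{\O}stergaard S{\o}rensen, \emph{Positivity and lower bounds to the decay of the atomic one-electron density}, preprint, 2006.

\bibitem{FHM} R.~Froese and I.~Herbst, \emph{A new proof of the Mourre estimate}, Duke Math. J. \textbf{49} (1982).

\bibitem{FH} R.~Froese and I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982).

\bibitem{FHlow} R.~Froese and I.~Herbst, \emph{Exponential lower bounds to solutions of the Schr\"odinger equation: lower bounds for the spherical average}, Comm. Math. Phys. \textbf{92} (1983).

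\bibitem{FHpat} R.~Froese and I.~Herbst, \emph{Patterns of exponential decay for solutions to second order elliptic equations in a sector of $\R^2$}, J. Analyse Math. \textbf{49} (1987).

\bibitem{He} I.~Herbst, \emph{Perturbation theory for the decay rate of eigenfunctions in the generalized $N$-body problem}, Comm. Math. Phys. \textbf{158} (1993).

\bibitem{HSk} I.~Herbst and E.~Skibsted, \emph{Decay of eigenfunctions of elliptic PDE's, II}, Adv. Math. \textbf{306} (2017).

\bibitem{HH} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, \emph{``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules}, Phys. Rev. A \textbf{16} (1977).

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators}, vols. III and IV, Springer, 1985.

\bibitem{HS} W.~Hunziker and I.~M. Sigal, \emph{The quantum $N$-body problem}, J. Math. Phys. \textbf{41} (2000).

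\bibitem{KD} J.~Katriel and E.~R. Davidson, \emph{Asymptotic behavior of atomic and molecular wave functions}, Proc. Natl. Acad. Sci. USA \textbf{77} (1980).

\bibitem{LS} E.~H. Lieb and B.~Simon, \emph{Pointwise bounds on eigenfunctions and wave packets in $N$-body quantum systems. VI}, Adv. in Appl. Math. \textbf{1} (1980).

\bibitem{MPL} M.~M. Morrell, R.~G. Parr and M.~Levy, \emph{Calculation of ionization potentials from density matrices and natural functions, and the long-range behavior of natural orbitals and electron density}, J. Chem. Phys. \textbf{62} (1975).

\bibitem{Pe} P.~Perry, \emph{Exponential bounds and semi-finiteness of point spectrum for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{92} (1984).

\bibitem{PSS} P.~Perry, I.~M. Sigal and B.~Simon, \emph{Spectral analysis of $N$-body Schr\"odinger operators}, Ann. of Math. \textbf{114} (1981).

\bibitem{Va} A.~Vasy, \emph{Exponential decay of eigenfunctions in many-body type scattering with second order perturbations}, J. Funct. Anal. \textbf{209} (2004).

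\end{thebibliography}

\end{document}
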